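# Submodular minimization under congruency constraints, for every modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for every fixed $m$, a submodular function can be minimized in strongly polynomial time over the sets of cardinality $t \bmod m$. More generally, one may prescribe a sum in any finite abelian group of order $m$. This answers a question of Nägele, Sudakov and Zenklusen, who solved the prime-power case. It also gives an exact polynomial algorithm for congruency-constrained minimum cuts with any fixed modulus, a problem that was open already for $m=6$. The running time is $n^{O(m)}$, and in the oracle model the exponent is optimal up to a constant factor. One lemma in the proof is a submodular analogue of the cut-tree property that Letchford and Theis used to separate blossom inequalities.

## 1. Introduction

Let $N$ be a set of $n$ elements. Let $\mathcal L\subseteq 2^N$ be a *ring family*, that is, a nonempty family closed under union and intersection. A function $f:\mathcal L\to\mathbb R$ is *submodular* if
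$$f(X\cup Y)+f(X\cap Y)\le f(X)+f(Y)\qquad\text{for all }X,Y\in\mathcal L.$$
As usual, $f$ is given by a value oracle and $\mathcal L$ by its digraph encoding.

Let $\Gamma$ be an abelian group of order $m$, let $\gamma:N\to\Gamma$, and write $\gamma(S)=\sum_{v\in S}\gamma(v)$. Given $t\in\Gamma$, we study the problem
$$\min\{f(S): S\in\mathcal L,\ \gamma(S)=t\}.\tag{P}$$
The case $\Gamma=\mathbb Z_m$, $\gamma\equiv1$ is *congruency-constrained submodular minimization*. Its restriction to directed cut functions is a special case of integer programming with bounded subdeterminants, whose complexity is a long-standing open problem [11, 13].

### Previous results

- Padberg and Rao [1] found minimum odd cuts using Gomory–Hu cut trees [2]. Rizzi [3] gave a short proof, and Letchford and Theis [4] extended the method to blossom separation.
- Grötschel, Lovász and Schrijver [5] solved (P) for $m=2$. Goemans and Ramakrishnan [6] extended their result to parity families.
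- Nägele, Sudakov and Zenklusen [11] solved the congruency-constrained problem in time $n^{2m+O(1)}$ when **$m$ is a prime power**. They also handled several congruences with a common prime-power modulus, and left other moduli open.
- For arbitrary fixed $m$ and undirected cut functions, Nägele and Zenklusen [12] gave a **randomized approximation scheme**.
- Nägele, Nöbel, Santiago and Zenklusen [14] decided **feasibility** of (P) for every fixed group. They record the optimization problem as open, even for linear $f$.

Mizutani's 2026 paper [16] solves other constrained versions of submodular minimization, and still lists prime powers as the known case for congruences.

There is a known barrier at $m=6$. The analysis in [11] reduces the problem to the nonexistence of certain intersection-closed set systems. Brakensiek, Gopi and Guruswami [15] showed that these systems exist whenever $m$ has two distinct prime factors. For such $m$ they proved that Horn satisfiability with a congruence has no polynomial algorithm under the Exponential Time Hypothesis, and they proposed a conjectural route to similar hardness for (P). They single out as open the problem of finding a minimum cut one of whose sides has size divisible by 6.

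### New results

**Theorem 1.** *For every finite abelian group of order $m$, problem (P) can be solved deterministically with $n^{24m+O(1)}$ oracle calls and arithmetic operations. For fixed $m$ the algorithm is strongly polynomial.*

**Corollary 2.** *For every fixed $m$, the following problems can be solved exactly in deterministic strongly polynomial time.*

1. *Submodular minimization subject to congruences $\sum_{v\in S}a_{jv}\equiv t_j \pmod{m_j}$, for $j=1,\dots,k$, with $m_1\cdots m_k\le m$.*
2. *Finding a minimum cut $\delta(S)$ with $|S|\equiv t\pmod m$. The graph may be directed or undirected, with nonnegative capacities, and the cut may be global or separate two given terminals.*
3. *The integer program $\min\{c^\top x: Tx\le b,\ a^\top x\equiv t \pmod m,\ x\in\mathbb Z^n\}$, where $T$ is the transpose of a network matrix and $a,b,c$ are integral.*

The algorithm is the partial enumeration scheme of [6, 11]. What is new is the following structural theorem, which shows that the scheme is correct for every group. Call a set $X$ *negative* if $g(X)<0$.

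**Theorem 3.** *Let $g:2^N\to\mathbb R$ be submodular with $g(\emptyset)=0$. Let $\gamma:N\to\Gamma$, where $\Gamma$ is abelian of order $m$. If no negative set $X$ has $\gamma(X)=0$, then some set of at most $12(m-1)$ elements meets every negative set.*

### The idea

One step of our proof has a parallel in the work of Letchford and Theis [4], who compute one cut tree for weights that ignore the parity constraint. They exchange an optimal set for a tree cut that is no heavier, and repair its parity afterwards. The underlying fact is that every tree edge leaving a cut of weight $\theta$ induces a cut of weight at most $\theta$. Hence the light tree cuts detect every parity condition that any light cut detects. The same tree works for all parity conditions, including one chosen after the tree is built.

We need this property for submodular functions that are not symmetric, where cut trees are not available. Section 2 provides a substitute. It yields a single element $z$ with the following property: for any set that avoids $z$, we can change its residue at a controlled cost.

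To prove Theorem 3, we construct $2(m-1)$ disjoint regions, each with such an element, and a negative set that avoids all these elements. We then pair up the regions. In each pair, adding one whole region lowers $g$ by enough to pay for a change of residue in the other. The resulting negative sets take every residue, including zero.

This argument adds and compares function values. The set systems of [11, 15] discard those values, which is why the barrier does not apply. The proof of Theorem 3 is self-contained.

## 2. A substitute for the cut tree

The *atoms* of a family $\mathcal C\subseteq2^P$ are the classes of elements of $P$ that belong to exactly the same members of $\mathcal C$. We write $\mathbf 1_Z\in\mathbb Z^P$ for the indicator vector of $Z$, and $P-z$ for $P\setminus\{z\}$.

**Lemma 4.** *Let $h:2^P\to\mathbb R$ be submodular, let $\theta\ge h(P)$, and put $\mathcal C_\theta=\{Z\subseteq P:h(Z)\le\theta\}$. The indicator vector of each atom of $\mathcal C_\theta$ is an integer combination of the vectors $\mathbf 1_Z$ with $Z\in\mathcal C_\theta$.*

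*Proof.* Let $\Lambda$ be the integer span of these vectors. It contains $\mathbf 1_P$.

If $Z,Z'\in\mathcal C_\theta$, then by submodularity at least one of $Z\cap Z'$ and $Z\cup Z'$ lies in $\mathcal C_\theta$. In either case the pointwise product
$$\mathbf 1_Z\mathbf 1_{Z'}=\mathbf 1_{Z\cap Z'}=\mathbf 1_Z+\mathbf 1_{Z'}-\mathbf 1_{Z\cup Z'}$$
lies in $\Lambda$. Thus $\Lambda$ is closed under pointwise products. The indicator of an atom is a product of vectors of the form $\mathbf 1_Z$ or $\mathbf 1_P-\mathbf 1_Z$ with $Z\in\mathcal C_\theta$. ∎

For an undirected cut function, the atoms of $\mathcal C_\theta$ are the components of a cut tree after deleting its edges of weight at most $\theta$. In that case Lemma 4 is the fact behind [1, 3, 4]. The uncrossing step is related to the treatment of odd sets in [5].

**Lemma 5 (repair lemma).** *Let $h:2^P\to\mathbb R$ be submodular and nonnegative, with $h(P)=0$. Let $\gamma:P\to\Gamma$, and let $H$ be a subgroup of $\Gamma$ with $\gamma(P)\notin H$. Then there is $z\in P$ such that, for every $Q\subseteq P-z$, some $Z\subseteq P$ satisfies*
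$$h(Z)\le h(Q)\qquad\text{and}\qquad\gamma(Z\setminus Q)\notin H.$$

*Proof.* Let $0=\theta_0<\dots<\theta_\ell$ be the values of $h$. The partition into atoms of $\mathcal C_{\theta_j}$ becomes finer as $j$ grows. Whenever a set with sum outside $H$ is partitioned, some part has sum outside $H$. We can therefore choose
$$P\supseteq C_0\supseteq C_1\supseteq\dots\supseteq C_\ell,$$
where $C_j$ is an atom of $\mathcal C_{\theta_j}$ and $\gamma(C_j)\notin H$. Pick $z\in C_\ell$.

Let $Q\subseteq P-z$, and let $j$ satisfy $h(Q)=\theta_j$. Since $Q\in\mathcal C_{\theta_j}$ and $z\notin Q$, the atom $C_j$ is disjoint from $Q$. Define a homomorphism $\varphi:\mathbb Z^P\to\Gamma$ by
$$\varphi(u)=\sum_{v\in P\setminus Q}u_v\,\gamma(v).$$
Then $\varphi(\mathbf 1_{C_j})=\gamma(C_j)\notin H$. By Lemma 4, some $Z\in\mathcal C_{\theta_j}$ has $\varphi(\mathbf 1_Z)\notin H$. Since $\varphi(\mathbf 1_Z)=\gamma(Z\setminus Q)$, this $Z$ is as required. ∎

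## 3. Two further tools

The first tool is a stabilizer argument of the kind familiar from Kneser's addition theorem.

**Lemma 6.** *Every abelian group $\Gamma$ of order $m\ge2$ has proper subgroups $H_1,\dots,H_{m-1}$, not necessarily distinct, with the following property. If $a_k\in\Gamma\setminus H_k$ for each $k$, then every element of $\Gamma$ equals $\sum_{k\in I}a_k$ for some $I\subseteq\{1,\dots,m-1\}$.*

*Proof.* Let $H_1,\dots,H_{m-1}$ be the kernels of the $m-1$ nontrivial characters $\Gamma\to\mathbb C^\times$. Put $\Sigma_0=\{0\}$, $\Sigma_k=\Sigma_{k-1}+\{0,a_k\}$ and $\Sigma=\Sigma_{m-1}$. Let $K$ be the subgroup $\{a\in\Gamma:\Sigma+a=\Sigma\}$.

Suppose $\Sigma_k+K=\Sigma_{k-1}+K$. Then $\Sigma_{k-1}+K$ is invariant under adding $a_k$. So is
$$\Sigma=\Sigma+K=(\Sigma_{k-1}+K)+\{0,a_k\}+\dots+\{0,a_{m-1}\},$$
and hence $a_k\in K$. Thus, whenever $a_k\notin K$, the set $\Sigma_k+K$ contains more cosets of $K$ than $\Sigma_{k-1}+K$ does.

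Exactly $[\Gamma:K]-1$ nontrivial characters are trivial on $K$. For each of them $K\subseteq H_k$, so $a_k\notin K$. Therefore $\Sigma=\Sigma+K$ contains all $[\Gamma:K]$ cosets. ∎

The second tool consists of standard facts about minimal minimizers. Let $g:2^N\to\mathbb R$ be submodular with $g(\emptyset)=0$. Call $Y$ *solid* if $g(Z)>g(Y)$ for every $Z\subsetneq Y$. The empty set is solid, and every nonempty solid set is negative.

For $U\subseteq N$, let $U^\circ$ be an inclusion-minimal minimizer of $g$ over the subsets of $U$, and put
$$w(U)=-g(U^\circ)\ge0.$$

**Lemma 7.**

*(a) If $Y$ is solid, then $g(X\cup Y)\le g(X)$ for every $X$. The inequality is strict if $Y\not\subseteq X$.*

*(b) The set $U^\circ$ is solid and contains every solid subset of $U$. In particular it is unique, and $U\subseteq W$ implies $U^\circ\subseteq W^\circ$.*

*(c) If $x\in U\subseteq W$, then $w(U)-w(U-x)\le w(W)-w(W-x)$.*

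*Proof.* Part (a) follows from $g(X\cup Y)-g(X)\le g(Y)-g(X\cap Y)$.

For (b), $U^\circ$ is solid by minimality. A solid $Y\subseteq U$ with $Y\not\subseteq U^\circ$ would give $g(U^\circ\cup Y)<g(U^\circ)$ by (a), which is impossible.

For (c), the union of $U^\circ$ and $(W-x)^\circ$ lies in $W$, and their intersection lies in $U-x$. Submodularity therefore gives $w(U)+w(W-x)\le w(W)+w(U-x)$. ∎

## 4. Proof of Theorem 3

The main step shows that deleting $O(m)$ elements reduces the problem to a proper subgroup.

**Proposition 8.** *Assume the hypotheses of Theorem 3, with $m\ge2$. Then there are a set $A\subseteq N$ with $|A|\le6(m-1)$, a proper subgroup $H$ of $\Gamma$, and a partition of $(N\setminus A)^\circ$ into blocks, such that:*

- *every block $C$ has $\gamma(C)\in H$;*
- *every solid subset of $N\setminus A$ is a union of blocks.*

*Proof.* Put $r=2(m-1)$. If $|N|\le3r$, take $A=N$, $H=\{0\}$ and the empty partition. So assume $|N|>3r$.

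Take $H_1,\dots,H_{m-1}$ from Lemma 6, and set $H_{k+m-1}=H_k$ for $1\le k\le m-1$. This defines $H_1,\dots,H_r$.

**Step 1. A subset on which single deletions have a small effect.**

Choose $A_0\subseteq N$ with $|A_0|\le r$ so that $w(N\setminus A_0)$ is minimum, and put $U_0=N\setminus A_0$. For $j=1,\dots,r$, obtain $U_j$ from $U_{j-1}$ by deleting one element whose deletion decreases $w$ the most. Put
$$U=U_r,\qquad \Delta=\max_{x\in U}\bigl(w(U)-w(U-x)\bigr).$$
Then $|N\setminus U|\le2r$.

By Lemma 7(c) and the greedy choice, each of the $r$ deletions decreased $w$ by at least $\Delta$. Together with the choice of $A_0$, this gives
$$w(N\setminus B)\ \ge\ w(U_0)\ \ge\ w(U)+r\Delta\qquad\text{for every }B\subseteq N\text{ with }|B|\le r.\tag{1}$$

**Step 2. The blocks.**

For $x,y\in U^\circ$, write $y\preceq x$ if every solid subset of $U$ that contains $y$ also contains $x$. This is a preorder. Call its equivalence classes *blocks*. Every solid subset of $U$ is a union of blocks. By Lemma 7(b), for $x\in U^\circ$,
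$$U^\circ\setminus(U-x)^\circ=\{y\in U^\circ:y\preceq x\}.\tag{2}$$

For $1\le i\le r$, let $T_i$ be the union of the blocks $C$ with $\gamma(C)\notin H_i$.

Suppose that $(U\setminus B)^\circ\cap T_i=\emptyset$ for some $i$ and some $B\subseteq U$ with $|B|\le r$. Then the proposition holds with $A=(N\setminus U)\cup B$, with $H=H_i$, and with the blocks contained in $(U\setminus B)^\circ$. We may therefore assume
$$(U\setminus B)^\circ\cap T_i\ne\emptyset\qquad\text{for all }i\text{ and all }B\subseteq U\text{ with }|B|\le r.\tag{3}$$
In particular every $T_i$ is nonempty. Hence $U^\circ\neq\emptyset$ and $w(U)>0$.

We will obtain a contradiction by constructing a negative set with sum zero.

**Step 3. Disjoint regions.**

We construct pairwise disjoint sets $R,P_1,\dots,P_r\subseteq U$ such that

- **(i)** $\gamma(P_i)\notin H_i$ for each $i$;
- **(ii)** $g(R\cup Z)\ge g(R\cup P_i)$ for each $i$ and each $Z\subseteq P_i$;
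- **(iii)** $g(R)\le r\Delta-w(U)$.

Choose $(x_1,\dots,x_r)\in T_1\times\dots\times T_r$ so that
$$V=(U\setminus\{x_1,\dots,x_r\})^\circ$$
has minimum cardinality. Put $Y_i=(U\setminus\{x_j:j\ne i\})^\circ$.

We claim that $x_i\in Y_i$. Otherwise $Y_i=V$ by Lemma 7(b). By (3) there is an element $x\in V\cap T_i$. Replacing $x_i$ by $x$ then replaces $V$ by a subset of $Y_i-x=V-x$. This contradicts minimality and proves the claim.

The set $\{y\in Y_i\cap T_i:y\preceq x_i\}$ is nonempty, since it contains $x_i$. Choose a $\preceq$-minimal element $y_i$ of this set, so that every member $y$ with $y\preceq y_i$ lies in the block of $y_i$. Define
$$W_i=(U-y_i)^\circ,\qquad P_i=Y_i\setminus W_i,\qquad R=W_1\cap\dots\cap W_r.$$

*Disjointness.* Let $j\ne i$. The solid set $Y_j$ does not contain $x_i$. Since $y_i\preceq x_i$, it does not contain $y_i$ either. By Lemma 7(b),
$$Y_j\subseteq W_i\qquad(j\ne i).\tag{4}$$
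Thus $W_i$ contains $R$ and every $P_j$ with $j\ne i$, and it is disjoint from $P_i$.

*Proof of (i).* By (2), $P_i=\{y\in Y_i:y\preceq y_i\}$. This is a union of blocks. By the choice of $y_i$, exactly one of these blocks lies in $T_i$, namely the block of $y_i$. Hence $\gamma(P_i)\notin H_i$.

*Proof of (ii).* By (4), $Y_i\cap W_i\subseteq R$. So for $Z\subseteq P_i$ we have $(R\cup Z)\cup Y_i=R\cup P_i$. Since $Y_i$ is solid, Lemma 7(a) gives (ii).

*Proof of (iii).* The function $\hat g=g+w(U)$ is submodular and nonnegative on the subsets of $U$. Hence $\hat g(W\cap W')\le\hat g(W)+\hat g(W')$ for all $W,W'\subseteq U$. It follows that
$$g(R)+w(U)\le\sum_{i=1}^r\hat g(W_i)=\sum_{i=1}^r\bigl(w(U)-w(U-y_i)\bigr)\le r\Delta.$$

**Step 4. A negative set that can be repaired in every region.**

For $Z\subseteq P_i$ put
$$h_i(Z)=g(R\cup Z)-g(R\cup P_i).$$
By (i) and (ii), Lemma 5 applies to $h_i$ and $H_i$. Let $z_i\in P_i$ be the element it provides. Put
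$$Y=(N\setminus\{z_1,\dots,z_r\})^\circ,\qquad M=Y\cup R.$$
By (1), $g(Y)\le-w(U)-r\Delta$. Since $Y\cap R\subseteq U$, we also have $g(Y\cap R)\ge-w(U)$. With (iii), this gives
$$g(M)\le g(Y)+g(R)-g(Y\cap R)\le-w(U)<0.\tag{5}$$

Let $Q_i=M\cap P_i$ and $c_i=h_i(Q_i)\ge0$. Since $z_i\notin Q_i$, Lemma 5 gives a set $Z_i\subseteq P_i$ with
$$h_i(Z_i)\le c_i\qquad\text{and}\qquad\gamma(Z_i\setminus Q_i)\notin H_i.\tag{6}$$

Let $X$ be any set with $R\subseteq X$ and $X\cap P_i=Q_i$, and let $Z\subseteq P_i$. Submodularity, applied to $X$ and $R\cup Z$, gives
$$g(X\cup Z)-g(X)\le h_i(Z)-h_i(Z\cap Q_i).$$
Take $Z=P_i$ and then $Z=Z_i$. Since $h_i(P_i)=0$ and $h_i\ge0$, we obtain
$$g(X\cup P_i)\le g(X)-c_i,\qquad g(X\cup Z_i)\le g(X)+c_i.\tag{7}$$

**Step 5. Pairing the regions.**

For $1\le k\le m-1$, name the two indices $k$ and $k+m-1$ as $p(k)$ and $q(k)$, in such a way that $c_{p(k)}\le c_{q(k)}$. For $I\subseteq\{1,\dots,m-1\}$ define
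$$X_I=M\ \cup\ \bigcup_{k=1}^{m-1}P_{q(k)}\ \cup\ \bigcup_{k\in I}Z_{p(k)}.$$
Add these pieces to $M$ one at a time. The regions $P_i$ are disjoint and each is used at most once, so (7) applies to every addition. Using (5),
$$g(X_I)\le g(M)-\sum_{k=1}^{m-1}c_{q(k)}+\sum_{k\in I}c_{p(k)}\le g(M)<0.$$
Moreover,
$$\gamma(X_I)=\gamma(X_\emptyset)+\sum_{k\in I}a_k,\qquad\text{where }a_k=\gamma(Z_{p(k)}\setminus Q_{p(k)}).$$
By (6), $a_k\notin H_{p(k)}=H_k$. Lemma 6 now gives an $I$ with $\gamma(X_I)=0$. So $X_I$ is a negative set with sum zero, contrary to the hypothesis. ∎

**Proof of Theorem 3.** We use induction on $m$. If $m=1$, every set has sum zero, so there are no negative sets.

Let $m\ge2$, and take $A$, $H$ and the blocks from Proposition 8. Form a new instance whose ground elements are the blocks. A block $C$ has label $\gamma(C)\in H$, and the value of a set of blocks is the value of $g$ on their union. This instance satisfies the hypotheses of the theorem for the group $H$.

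By induction, we can select at most $12(|H|-1)$ blocks so that every negative union of blocks includes a selected one. Let $A'$ consist of one element from each selected block.

Let $X$ be a negative set disjoint from $A$. Then $X^\circ$ is a negative solid subset of $N\setminus A$, so it is a negative union of blocks. Hence $X^\circ$ meets $A'$, and so does $X$.

Thus $A\cup A'$ meets every negative set. Since $|H|\le m/2$,
$$|A\cup A'|\le6(m-1)+12(m/2-1)\le12(m-1).\qquad∎$$

## 5. The algorithm

We first extend Theorem 3 to ring families by a standard device.

**Lemma 9.** *Theorem 3 remains true if $g$ is defined only on a ring family $\mathcal D$ containing $\emptyset$.*

*Proof.* Take the ground set to be the union of all members of $\mathcal D$. Let $\overline X$ be the smallest member of $\mathcal D$ containing $X$. Put $L=2\max_{D\in\mathcal D}|g(D)|$ and
$$\tilde g(X)=g(\overline X)+L\,|\overline X|-L\,|X|.$$
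The function $D\mapsto g(D)+L|D|$ is submodular and nondecreasing on $\mathcal D$. Also $\overline{X\cup Y}=\overline X\cup\overline Y$ and $\overline{X\cap Y}\subseteq\overline X\cap\overline Y$. Hence $\tilde g$ is submodular.

The function $\tilde g$ agrees with $g$ on $\mathcal D$ and is nonnegative elsewhere. So $g$ and $\tilde g$ have the same negative sets, and Theorem 3 applies to $\tilde g$. ∎

For disjoint $A,B\subseteq N$, put $\mathcal L_{A,B}=\{X\in\mathcal L:A\subseteq X\subseteq N\setminus B\}$. The passage from Theorem 3 to the next statement follows [6, 11].

**Theorem 10.** *Let $S$ be an inclusion-minimal optimal solution of (P). There are $A\subseteq S$ and $B\subseteq N\setminus S$, each of size at most $12(m-1)$, such that $S$ is the unique inclusion-minimal minimizer of $f$ over $\mathcal L_{A,B}$.*

*Proof.* On the ring family $\{Y\subseteq S:S\setminus Y\in\mathcal L\}$, consider the submodular function
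$$g_1(Y)=f(S\setminus Y)-f(S)-\varepsilon|Y|.$$
If $Y\ne\emptyset$ and $\gamma(Y)=0$, then $S\setminus Y$ is a feasible proper subset of $S$, so $f(S\setminus Y)>f(S)$. Hence, for small enough $\varepsilon>0$, no negative set of $g_1$ has sum zero. Lemma 9 gives $A\subseteq S$ with $|A|\le12(m-1)$ such that
$$f(X)>f(S)\qquad\text{for all }X\in\mathcal L\text{ with }A\subseteq X\subsetneq S.\tag{8}$$

On the ring family $\{Y\subseteq N\setminus S:S\cup Y\in\mathcal L\}$, consider
$$g_2(Y)=f(S\cup Y)-f(S).$$
By optimality of $S$, no negative set of $g_2$ has sum zero. Lemma 9 gives $B\subseteq N\setminus S$ with $|B|\le12(m-1)$ such that
$$f(X)\ge f(S)\qquad\text{for all }X\in\mathcal L\text{ with }S\subseteq X\subseteq N\setminus B.\tag{9}$$

Now let $X\in\mathcal L_{A,B}$. Submodularity, (9) and (8) give
$$f(X)\ge f(X\cap S)+f(X\cup S)-f(S)\ge f(X\cap S)\ge f(S).$$
The last inequality is strict unless $S\subseteq X$. So $S$ is a minimizer over $\mathcal L_{A,B}$, and every minimizer contains it. ∎

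**Proof of Theorem 1.** Put $d=12(m-1)$. The algorithm is as follows.

1. For all disjoint $A,B\subseteq N$ with $|A|,|B|\le d$ and $\mathcal L_{A,B}\ne\emptyset$, compute the minimal minimizer of $f$ over $\mathcal L_{A,B}$, ignoring the group constraint.
2. Among the computed sets with sum $t$, return one of least value. If there is none, report that (P) is infeasible.

By Theorem 10, if (P) is feasible then an optimal solution is among the computed sets.

There are $O(n^{2d})$ pairs $(A,B)$. Submodular minimization over a ring family takes strongly polynomial time [7, 8, 9]. The minimal minimizer can be found with at most $n+1$ such minimizations: it consists of the elements whose exclusion raises the minimum or leaves no admissible set. ∎

**Proof of Corollary 2.** For part 1, take $\Gamma=\mathbb Z_{m_1}\times\dots\times\mathbb Z_{m_k}$ and $\gamma(v)=(a_{1v},\dots,a_{kv})$.

For part 2, cut functions are submodular, and the sets containing one given terminal but not the other form a ring family. For global cuts, try all ordered pairs of terminals.

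For part 3 we use the reduction of Nägele, Santiago and Zenklusen [13, §4.2], in the form stated in [14, §3]. For any fixed $m$, it reduces the integer program in strongly polynomial time to minimizing a linear function over a ring family subject to one congruence modulo $m$. That is an instance of (P). ∎

## 6. The exponent must be linear in $m$

The following is a standard hidden-set argument; compare [10].

**Proposition 11.** *Let $2\le m\le n$. Any algorithm that solves (P) for $\Gamma=\mathbb Z_m$ with probability at least $2/3$ needs at least $\frac23\binom n{m-1}-1$ oracle calls in the worst case.*

*Proof.* For $T\subseteq N$ with $|T|=m-1$, define $f_T(S)=|S|(2n-|S|)$ for $S\ne T$, and let $f_T(T)$ be one less than this formula gives.

For incomparable $X$ and $Y$, the function $|S|(2n-|S|)$ satisfies the submodular inequality with slack $2\,|X\setminus Y|\,|Y\setminus X|\ge2$. Hence $f_T$ is submodular. Since $k(2n-k)$ is strictly increasing for $0\le k\le n$, the set $T$ is the unique optimum subject to $|S|\equiv m-1\pmod m$.

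Choose $T$ uniformly at random. A query at $S$ reveals only whether $S=T$. So an algorithm making at most $q$ queries outputs $T$ with probability at most $(q+1)/\binom n{m-1}$. ∎

Thus, for each fixed modulus $m\ge2$, the oracle complexity of congruency-constrained submodular minimization is $n^{\Theta(m)}$.

We have not optimized the constant 12. For prime-power moduli, enumeration depth $m-1$ suffices [11], and we do not know whether it suffices for all $m$. The broader question from [11] about arbitrary intersections of parity families, partly answered in [16], is not settled here.
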